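\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{examples}[theo]{Examples}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\al}{\mathfrak{a}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\La}{\Lambda}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Fr}{\operatorname{Frac}_{\mathrm{gr}}}

\title{Completely prime ideals of quantum affine algebras and Poisson subvarieties of loop groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
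For every untwisted affine Lie algebra $\gh$ and transcendental $q$, we classify the completely prime ideals of $U_q^+(\gh)$. We also classify the Poisson prime ideals of the coordinate ring of the corresponding pro-unipotent loop group, and we show that the two sets are in bijection. On both sides, a nonzero torus-invariant ideal is given by an element of the extended affine Weyl group and an irreducible family of tuples of polynomials. This extends the correspondence between invariant primes and torus orbits of symplectic leaves from finite matrices to infinite periodic matrices.
\end{abstract}

\section*{Introduction.}

One Bruhat interval indexes three families: the cells of totally nonnegative matrices, the torus orbits of symplectic leaves in the matrix Poisson variety, and the torus-invariant primes of quantum matrices. Goodearl, Launois and Lenagan showed that corresponding members of these families are determined by the same minors \cite{GLL,GLL2}. Invariant primes are likewise indexed by Weyl group elements for $U_q^+(\g)$ with $\g$ semisimple \cite{Gor}, and for quantum Schubert cell algebras \cite{MC,Yak}, including those of Kac--Moody type \cite{GY}. All these algebras are noetherian and have finitely many invariant primes.

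This paper treats the whole algebra $U_q^+(\gh)$ of an untwisted affine Lie algebra. It quantises the coordinate ring of a pro-unipotent loop group $\mathcal N$. In type $A$, the elements of $\mathcal N$ are infinite periodic unitriangular matrices, whose total positivity was developed by Lam and Pylyavskyy \cite{LP}. The algebra is not noetherian, and it turns out that the affine Weyl group accounts for only a small part of its invariant primes.

The answer is as follows. Let $r$ be the rank of $\g$. For a dominant coweight $\lambda$, let $\DD_\lambda$ be the affine variety of tuples of polynomials $p=(p_1,\dots,p_r)$ with $p_i(0)=1$ and $\deg p_i=(\lambda,\alpha_i)$. Let $\mathcal S$ be the set of pairs $(w,\lambda)$, with $w$ in the extended affine Weyl group, such that $t_\lambda w$ lies in the affine Weyl group. Write $m(w)$ for the multiplicity of $-1$ as an eigenvalue of the linear part of $w$. Our main result, Theorem \ref{main}, identifies both the nonzero completely prime ideals of $U_q^+(\gh)$ and the nonzero Poisson prime ideals of $\mathcal O(\mathcal N)$ with
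\[
\bigsqcup_{(w,\lambda)\in\mathcal S}\operatorname{Spec}\mathcal O\bigl(\DD_\lambda\times(\C^\times)^{m(w)}\bigr).
\]
The ideals invariant under the maximal torus of $\g$ are parametrised by the same set with the factors $\C^\times$ omitted (Theorem \ref{invariant}). In particular, every proper irreducible Poisson subvariety of $\mathcal N$ is finite dimensional. The familiar Schubert ideals are the invariant ideals with $\lambda=0$.

The closest earlier work known to us is the following. Narayanan \cite{Nar} carried Joseph's methods over to a part of the spectrum of an affine quantum function algebra. Williams \cite{Wil} described the symplectic leaves of minimal Kac--Moody groups, which consist of polynomial loops. For a rational bracket on matrix polynomials, Shapiro \cite{Sha} described the leaves by Smith normal forms. Ideals of enveloping algebras of loop algebras, and Poisson ideals for the linear bracket, are studied in \cite{BS,PS}.

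Our method applies to the quantum and Poisson cases at once. We show that an invariant ideal is recovered from a single torus-fixed point of the affine flag variety, found in the Schubert stratum farthest from the origin. This point generates a module over the Borel subalgebra. The module has a unique simple quotient, which is finite dimensional and from which $w$ and $p$ can be read off. We borrow Joseph's use of commutation relations to detect extremal weights \cite[Chapter 9]{Jos}, and the highest weight theory of Hernandez and Jimbo \cite{HJ}. The characters in Lemma \ref{start} are modelled on the one-dimensional modules of shifted quantum affine algebras \cite{Her}.

Unlike its finite type counterpart, $U_q^+(\gh)$ also has prime ideals that are not completely prime, such as the annihilators of its finite dimensional simple modules of dimension greater than one. We do not classify these, and we do not claim that our bijection preserves inclusions.

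\medskip
The following notation is fixed.
\begin{enumerate}
\item[$\bullet$] $\g$ is a simple complex Lie algebra. The simple roots of $\gh$ are $\alpha_0,\dots,\alpha_r$, the root lattice is $Q$, and the null root is $\delta$. We have $(\alpha_i,\alpha_i)=2d_i$, with coprime integers $d_i$.
\item[$\bullet$] $P_+$ is the monoid generated by the fundamental weights of $\gh$, and $\rho$ is their sum. We set $k_\La=(\La,\delta)$, which is divisible by every $d_i$.
\item[$\bullet$] $T=\operatorname{Hom}(Q/\Z\delta,\C^\times)$. A \emph{$T$-weight} is a weight modulo $\delta$. The word \emph{homogeneous} refers to weights, and \emph{$T$-homogeneous} to $T$-weights.
\item[$\bullet$] $W_0\subset W\subseteq\widetilde W$ are the finite, affine and extended affine Weyl groups. They act on the affine space of real $T$-weights $x$ with $(x,\delta)=1$. Roots are affine functions on this space, and $\al$ is the open alcove on which all $\alpha_i>0$. We set $x_0=\rho/k_\rho\in\al$.
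\item[$\bullet$] For a regular vector $\eta$ and a dominant coweight $\lambda$, we write $\lambda_\eta$ for the $W_0$-conjugate of $\lambda$ in the closed Weyl chamber of $\eta$.
\item[$\bullet$] $K$ denotes an algebraically closed extension of $\C$ of the same cardinality as $\C$.
\end{enumerate}

\section{Quantum and Poisson coordinate rings.}

\subsection{The algebra $A$.}

In the \emph{quantum case}, $q\in\C$ is transcendental, $q_i=q^{d_i}$ and $U=U_q(\gh)$. We use the coproduct, pairing and braid operators $T_i$ of \cite{Jan}, so that $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$ and $\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i$. In the \emph{Poisson case}, $q=1$ and $U=U(\gh)$. The Borel subalgebra $U^{\ge0}$ is generated by the $E_i$ and the $K_i^{\pm1}$ (respectively, the simple coroots), so it detects only $T$-weights.

Let $A$ be the graded dual of $U^-$, with the product dual to $\Delta$. Here functionals are extended to $U^{\le0}$ by $a(yK_\mu)=a(y)$. Let $e_i\in A$ be dual to $F_i$.

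In the quantum case, the pairing identifies $A$ with $(U^+)^{\mathrm{op}}\cong U^+$. In the Poisson case, $A=\mathcal O(\mathcal N)$. Its bracket is the semiclassical limit of the quantum commutator, and the $e_i$ generate it as a Poisson algebra.

We denote by $\mathcal X$ the set of completely prime ideals of $A$ in the quantum case, and the set of Poisson prime ideals of $A$ in the Poisson case. Its $T$-invariant members form the subset $\mathcal X^T$.

\subsection{The homogeneous coordinate ring.}

Let $R_\La$ be the graded dual of the integrable module $V(\La)$, with the right action $(xu)(m)=x(um)$. A functional on $V(\La)_\mu$ is said to have weight $\mu$. The space $R=\bigoplus_{\La\in P_+}R_\La$ has the product dual to $V(\La+\La')\to V(\La)\otimes V(\La')$. We always use the twisted product
\[
x\circ y=q^{(\La',\La-\mu)}xy\qquad(x\in R_\La\text{ of weight }\mu,\ y\in R_{\La'}).
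\]
It satisfies
\begin{equation}\label{leibniz}
(x\circ y)u=\sum q^{-(\La',\wt u_{(1)})}(xu_{(1)})\circ(yu_{(2)}).
\end{equation}

For $v\in W$, let $m_v\in V(\La)$ be the standard extremal vector of weight $v\La$, and let $c_v=c_{v,\La}\in R_\La$ be the dual vector. Define $j_v:R_\La\to A$ by $j_v(x)(u)=x(um_v)$. The definitions give
\begin{equation}\label{jmult}
j_v(x\circ y)=q^{(v\La'-\La',\mu)}j_v(x)j_v(y),\qquad j_v(c_v)=1.
\end{equation}
The scalar depends on $\mu$ only modulo $\delta$. This is the reason for the twist.

The map $j=j_1$ is injective on each $R_\La$, and the images exhaust $A$. In particular, $R$ is a domain. Commuting $E_i$ past $U^-$ \cite[6.17]{Jan} gives, in the two cases respectively,
\begin{equation}\label{inner}
j(xE_i)=a\,e_ij(x)+b\,j(x)e_i,\qquad j(xE_i)=a\{e_i,j(x)\}+b\,e_ij(x).
\end{equation}
The scalars depend only on $i$, $\La$ and the $T$-weight of $x$. In the second formula, $a$ is a nonzero constant and $b$ is additive in $\La$ and the $T$-weight.

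Call an ideal $I=\bigoplus I_\La$ of $R$ \emph{admissible} if it is completely prime, is stable under $T$ and $U^+$, and contains no $c_{1,\La}$.

\begin{lem}\label{admissible}
The map $P\mapsto\bigoplus_\La\{x\in R_\La\mid j(x)\in P\}$ is a bijection from $\mathcal X^T$ onto the set of admissible ideals.
\end{lem}

\begin{proof}
This ideal is admissible by \eqref{jmult} and \eqref{inner}. Conversely, let $I$ be admissible. Since $j(c_1\circ x)=j(x)$ and $c_1$ is regular modulo $I$, the union $P=\bigcup j(I_\La)$ is a $T$-invariant completely prime ideal whose preimage is $I$. In the Poisson case, \eqref{inner} gives $\{e_i,P\}\subseteq P$ for all $i$, so $P$ is a Poisson ideal.
\end{proof}

\subsection{Root vectors.}

Consider a generic line $y_0+t\eta$ with $y_0\in\al$. A positive real root $\beta$ is \emph{forward} if $(\beta,\eta)<0$, and \emph{backward} otherwise. List the forward roots as $\beta_1,\beta_2,\dots$ in the order in which they vanish as $t$ increases from $0$. List the backward roots as $\beta_0,\beta_{-1},\dots$ in the order in which they vanish as $t$ decreases. The line determines a doubly infinite reduced word, and hence root vectors $E_\beta$ and $F_\beta$, which are braid conjugates of Chevalley generators.

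We use the following standard facts; see \cite[Chapters 38 and 40]{Lus} and \cite{Be2,Dam,Kim,MT}.

\begin{enumerate}
\item[(R1)] There are commutative polynomial algebras $\HH^\pm_\eta\subset U^\pm$, with weights in $\Z\delta$, such that the monomials
\[
E_{\beta_0}^{a_0}E_{\beta_{-1}}^{a_{-1}}\cdots h\cdots E_{\beta_2}^{a_2}E_{\beta_1}^{a_1}
\]
form a basis of $U^+$ as $h$ runs over a basis of $\HH_\eta^+$. The same holds for the reversed order, and for $U^-$. The forward monomials and the backward monomials span subalgebras. These subalgebras and $\HH_\eta^\pm$ depend only on the chamber of $\eta$. If $(\alpha_i,\eta)>0$, then $T_i\HH^+_\eta=\HH^+_{s_i\eta}$.

\item[(R2)] $A$ has a basis of ordered monomials in elements $e_\beta$ and a commutative subalgebra $\HH^\vee_\eta$. Such a monomial vanishes on a monomial of $U^-$, ordered as displayed, unless their real exponents agree. In the quantum case this is the image of the basis in (R1). In the Poisson case one takes coordinates on the ordered product of root subgroups.

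\item[(R3)] Suppose that the ray $t\ge0$ meets $v\al$, and let $l=\ell(v)$. The monomials in $E_{\beta_1},\dots,E_{\beta_l}$ span a subalgebra $N$. The monomials that do not involve $\beta_1,\dots,\beta_l$, in either order, span the subalgebras $U_v^\pm=U^\pm\cap T_vU^\pm$. The corresponding monomials of $A$ span the subalgebra $A_v=\bigcup_\La j_v(R_\La)$. Let the subscript $+$ denote augmentation ideals. For homogeneous $u\in N_+$ and $u'\in(U_v^-)_+$,
\[
\Delta(u)\in K_{\wt u}\otimes u+N_+U^0\otimes U^+,\qquad
\Delta(u')\in1\otimes u'+(U_v^-)_+\otimes U^{\le0}.
\]

\item[(R4)] Let $M(\La)\to V(\La)$ be the $T_v$-twisted Verma module, with generator mapping to $m_v$. Acting on the generator identifies $M(\La)$ with $N\otimes U_v^-$, and also with $U_v^-\otimes N$. For fixed $\nu$, the map to $V(\La)$ is bijective in weight $v\La+\nu$ when $\La$ is sufficiently dominant.
\end{enumerate}

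The weights of $N$ lie in $-vQ_+$. Consequently, for each $x\in R$, only finitely many weights $\nu$ of $N$ satisfy $xU^+_\nu\ne0$.

\subsection{Drinfeld generators.}

Suppose first that $\eta$ is dominant. We recall some results of \cite{Be1,Be2,Dam}. The backward subalgebra is generated by the Drinfeld generators $x^+_{i,n}$ with $1\le i\le r$ and $n\ge0$. The algebra $\HH^\pm_\eta$ is generated by elements $h_{i,\pm n}$ with $n\ge1$. In the quantum case, set $C=K_\delta$ and $\kappa^n_{ij}=[na_{ij}]_{q_i}/\bigl(n(q_j-q_j^{-1})\bigr)$, where $(a_{ij})$ is the Cartan matrix. Then
\begin{equation}\label{drinfeld}
\begin{aligned}
{}[h_{i,n},h_{j,-m}]&=\delta_{nm}\kappa^n_{ij}(C^n-C^{-n}),\\
[h_{j,-n},x^+_{i,m}]&=(q_i-q_i^{-1})\kappa^n_{ij}C^{-n}x^+_{i,m-n}.
\end{aligned}
\end{equation}
The pairing of $\HH_\eta^-$ with $\HH_\eta^+$ is the Hopf pairing of polynomial algebras on primitive generators with $(h_{j,-n},h_{i,n})=-\kappa_{ij}^n$, and the matrices $\kappa^n$ are invertible. Set
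\[
\psi_i(z)=\sum_n\psi_{i,n}z^n=\exp\Bigl((q_i-q_i^{-1})\sum_{n\ge1}h_{i,n}z^n\Bigr).
\]
For $a\ge1$ and $b\ge0$, we have
\begin{equation}\label{psi}
E_{a\delta-\alpha_i}x^+_{i,b}-q_i^{-2}x^+_{i,b}E_{a\delta-\alpha_i}\in\C^\times\psi_{i,a+b}.
\end{equation}

For general $\eta$, choose $\sigma\in W_0$ with $\sigma^{-1}\eta$ dominant. We use the same symbols for the images of all these elements under $T_\sigma$. The $h_{i,\pm n}$ then generate $\HH^\pm_\eta$, and $x^+_{i,1}$ still lies in $U^+$.

\begin{lem}\label{coherent}
To each tuple $p$ of series $p_i=\sum_sp_{i,s}z^s\in1+zK[[z]]$ one can attach a formal linear combination $H_p$ of the $h_{j,-n}$, with the following properties.
\begin{enumerate}
\item Evaluation at $e^{H_p}$ is a character $\chi_p:\HH^\vee_\eta\to K$, whose image is generated by the coefficients of $p$. Every character arises in this way. In the quantum case, $\chi_p(\psi_i(z))=p_i(z)$.
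\item $e^{-H_p}x^+_{i,n}e^{H_p}=\sum_sp_{i,s}C^{-s}x^+_{i,n-s}$, where $C=1$ in the Poisson case.
\item The vector $e^{H_p}m_v$ in the completion of $K\otimes V(\La)$ is an eigenvector of $\HH^+_\eta$. Write $k=k_\La$. In the quantum case, $\psi_i(z)$ acts by $p_i(q^{-k}z)/p_i(q^kz)$. In the Poisson case, $\sum_{n\ge1}h_{i,n}z^n$ acts by $-(k/d_i)zp_i'/p_i$.
\end{enumerate}
\end{lem}

\begin{proof}
In the quantum case, define $H_p$ by $(q_i-q_i^{-1})\sum_n(H_p,h_{i,n})z^n=\log p_i(z)$. Part 1 follows from the description of the pairing. Parts 2 and 3 follow from \eqref{drinfeld}, since $h_{i,n}m_v=0$. In the Poisson case, take $H_p=-\sum_i\varpi_i^\vee\otimes\log p_i(t^{-1})$, where the $\varpi_i^\vee$ are the fundamental coweights of the chamber, and compute in $\gh$.
\end{proof}

Now let $p\in\DD_\lambda(K)$. The eigenvalues in part 3 are then those of the highest vector of a finite dimensional simple module $L_\La(p)$ of level zero and highest weight $k\lambda$.

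In the quantum case, this is the module with Drinfeld polynomials
\[
\prod_{s=0}^{n_i-1}p_i(q_i^{2s+1-n_i}z),\qquad n_i=k/d_i.
\]
It remains simple over $U^{\ge0}$; see \cite[Section 3.2]{HJ}. In the Poisson case, write $p_i=\prod_a(1-az)^{(\lambda_a,\alpha_i)}$ and take the tensor product of the evaluation modules of highest weights $k\lambda_a$ at the points $a$. It is simple over $U^{\ge0}$ because these points are distinct and nonzero.

For $w\in\widetilde W$, let $L_\La(w,p)$ be the $U^{\ge0}$-module obtained from $L_\La(p)$ by adding $w\La$ to all its $T$-weights.

\section{Points and their types.}

\begin{defi}
A \emph{point} is a family $\xi=(\xi_\La)$ of nonzero $T$-homogeneous linear maps $\xi_\La:R_\La\to K$ such that
\[
\xi(x\circ y)=\gamma_{\La,\La'}\,\xi(x)\xi(y)\qquad(x\in R_\La,\ y\in R_{\La'})
\]
for some constants $\gamma_{\La,\La'}\in\C^\times$. We set $I(\xi)=\bigoplus_\La\{x\in R_\La\mid\xi(xU^+)=0\}$.
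\end{defi}

We view $\xi_\La$ as a vector in the completion of $K\otimes V(\La)$, and we write $Z_\La$ for the $K$-span of $U^+\xi_\La$. The spaces $Z_\La$ and $R_\La/I(\xi)_\La$ have the same $T$-weights.

A point is \emph{$\eta$-highest} if each $\xi_\La$ is an eigenvector of $\HH_\eta^+$ and is killed by all homogeneous $u\in U^+$ with $(\wt u,\eta)>0$. By (R1), $K\xi_\La$ is then the top $T$-weight space of $Z_\La$ in the direction $\eta$. As usual, $Z_\La$ has a unique simple quotient, which is determined by the $T$-weight and the eigenvalues of $\xi_\La$. We say that $\xi$ has \emph{type} $(w,p)$ if it is $\eta$-highest for some $\eta$ and this quotient is $L_\La(w,p)$ for every $\La$.

For $p\in\DD_\lambda(K)$, let $\qq(p)$ be the kernel of the evaluation map $\mathcal O(\DD_\lambda)\to K$.

\begin{lem}\label{pointideal}
For every point $\xi$, the ideal $I(\xi)$ is admissible. It is nonzero if $\xi$ is $\eta$-highest.
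\end{lem}

\begin{proof}
Stability under $T$ and $U^+$ is clear, and $I(\xi)$ is an ideal by \eqref{leibniz}. It contains no $c_1$, because $c_1U^+=R_\La$.

Regard $\varphi_x:u\mapsto\xi(xu)$ as a formal sum of homogeneous elements of the graded dual of $U^+$ over $K$. This dual is a domain. Order $Q$ totally, refining the order by height. By \eqref{leibniz}, the lowest term of $\varphi_{x\circ y}$ is a nonzero multiple of the product of the lowest terms of $\varphi_x$ and $\varphi_y$. Hence $I(\xi)$ is completely prime.

Finally, if $\xi$ is $\eta$-highest, then the $T$-weights of $Z_\rho$ are bounded in the direction $\eta$, while those of $R_\rho$ are not.
\end{proof}

\begin{prop}\label{unique}
If $\xi$ has type $(w,p)$, where $(w,\lambda)\in\mathcal S$ and $p\in\DD_\lambda(K)$, then $I(\xi)$ determines $w$, $\lambda$ and $\qq(p)$.
\end{prop}

\begin{proof}
Let $L=L_\rho(w,p)$. Every nonzero $U^{\ge0}$-submodule of $R_\rho/I(\xi)_\rho$ contains an element $x$ that has the $T$-weight of $\xi_\rho$ and satisfies $\xi(x)\ne0$. As a functional on $Z_\rho$, such an $x$ kills the maximal submodule. Thus $xU^{\ge0}$ embeds in $L^*$, and it spans $L^*$ over $K$ because $L$ is simple. Its annihilator is therefore $\operatorname{Ann}L$. It follows that $\operatorname{Ann}L$ is the largest annihilator of a nonzero submodule of $R_\rho/I(\xi)_\rho$, so it is determined by $I(\xi)$.

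This annihilator determines the set of $T$-weights of $L$. Their convex hull is $w\rho+k_\rho\operatorname{conv}(W_0\lambda)$, which gives $\lambda$ and $wx_0$. Since $t_\lambda w\in W$ and $x_0\in\al$, we recover $w$.

The projection of $L$ onto its top weight space is given by an element of the Cartan part of $U^{\ge0}$. Hence $\operatorname{Ann}L$ determines all polynomial relations over $\C$ among the eigenvalues of the $h_{i,n}$ on that space. These eigenvalues are fixed nonzero multiples of the coefficients of the series $\log p_i$, so we recover $\qq(p)$.
\end{proof}

\section{Slices.}

In this section $I$ is an admissible ideal. We set
\[
S(I)=\{v\in W\mid c_{v,\rho}\notin I\}.
\]
This set contains $1$. For $v\in S(I)$, no $c_{v,\La}$ lies in $I$, since each divides a power of $c_{v,\rho}$.

\begin{lem}\label{finite}
If $I\ne0$, then $S(I)$ is finite.
\end{lem}

\begin{proof}
Take a nonzero $T$-homogeneous $x\in I_\La$, and let $x'$ be its homogeneous component of lowest weight. The Demazure modules $U^+m_v$ increase with $v$ and exhaust $V(\La)$. So there is $v_0$ such that $x'$ is nonzero on $U^+m_v$ for all $v\ge v_0$.

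For such $v$, choose a homogeneous $u\in U^+$ with $x'(um_v)=1$. Since $v\La+n\delta$ is not a weight for $n>0$, we get $c_v=xu\in I$. All but finitely many $v$ satisfy $v\ge v_0$, because the proper parabolic subgroups of $W$ are finite.
\end{proof}

Fix $v$ as in (R3), and set $R^N=\{x\in R\mid xN_+=0\}$. By \eqref{leibniz} and (R3), for $T$-homogeneous $x\in R^N_\La$ and homogeneous $u\in N$,
\begin{equation}\label{Nlinear}
(x\circ y)u=q^{(\wt x,\wt u)}x\circ(yu).
\end{equation}
Thus $R^N$ is a subalgebra. It contains every $c_v$. By (R4), $j_v$ is injective on each $R^N_\La$.

\begin{lem}\label{projector}
Let $x\in R_\La$ be $T$-homogeneous. For sufficiently dominant $\La'$, the algebra $R^N$ contains a $T$-homogeneous element
\[
x^\natural=c_{v,\La'}\circ x+\sum_sy_s\circ(xu_s),
\]
where $y_s\in R_{\La'}\cap\ker j_v$ and $u_s\in N_+U^+$.
\end{lem}

\begin{proof}
Let $m$ generate $M(\La')$. By (R3) and (R4),
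\[
M(\La')\otimes V(\La)=\bigl(Nm\otimes V(\La)\bigr)\oplus\bigl(N(U_v^-)_+m\otimes V(\La)\bigr)
\]
as $N$-modules. The first summand is free on $m\otimes V(\La)$, because $\Delta(u)$ equals $u\otimes1$ plus terms whose first factors have smaller height. So there is a unique $N$-invariant functional $\Pi$ that vanishes on the second summand and satisfies $\Pi(m\otimes-)=x$.

For homogeneous $u\in N_+$, we have $\Pi(\Delta(u)(m\otimes-))=0$. By induction on height, $\Pi(um\otimes-)=xu^\sharp$ for some $u^\sharp\in N_+U^+$ of the same weight as $u$. This vanishes unless $\wt u$ lies in a finite set that does not depend on $\La'$. By (R4), $\Pi$ descends to $V(\La')\otimes V(\La)$ for sufficiently dominant $\La'$. A multiple of its restriction to $V(\La'+\La)$ has the required form.
\end{proof}

\begin{prop}\label{slice}
Let $v\in S(I)$. Then $\pp=\bigcup_\La j_v(I_\La)$ is a $T$-invariant completely prime ideal of $A_v$, and
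\[
I_\La=\{x\in R_\La\mid j_v(xN)\subseteq\pp\}.
\]
\end{prop}

\begin{proof}
By \eqref{jmult}, $\pp$ is a $T$-invariant ideal. We may work with $T$-homogeneous elements throughout. We claim that
\begin{equation}\label{claim}
x\in R^N_\La\ \text{ and }\ j_v(x)\in\pp\quad\Longrightarrow\quad x\in I.
\end{equation}
Indeed, write $j_v(x)=j_v(x')$ with $x'\in I$. Then $x'^\natural\in I\cap R^N$, and $j_v(x'^\natural)$ is a nonzero multiple of $j_v(x)$. Multiply $x$ and $x'^\natural$ on the left by elements $c_v$ so that their degrees agree. The two products are proportional, by the injectivity of $j_v$. Hence $c_v\circ x\in I$, and so $x\in I$.

By Lemma \ref{projector}, every $T$-homogeneous element of $A_v$ is the image of an element of $R^N$. Therefore \eqref{claim} shows that $\pp$ is completely prime.

If $x\in I$, then clearly $j_v(xN)\subseteq\pp$. If $x\notin I$, choose a homogeneous $u\in N$ of maximal height with $xu\notin I$. Then $xuN_+\subseteq I$, so $(xu)^\natural\equiv c_v\circ(xu)\not\equiv0$ modulo $I$. By \eqref{claim}, $j_v(xu)\notin\pp$.
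\end{proof}

\section{The point attached to an ideal.}

In this section $I$ is a nonzero admissible ideal and $y_0$ is a generic point of $\al$. Choose $v\in S(I)$ with $|vx_0-y_0|$ maximal. Set $\eta=vx_0-y_0$, and use the root vectors of the line $y_0+t\eta$.

\begin{prop}\label{point}
There are $\lambda$, $K$ and $p\in\DD_\lambda(K)$ such that $\xi=e^{H_p}m_v$ is an $\eta$-highest point of type $(t_{-\lambda_\eta}v,\,p)$, and
\[
I_\La=I(\xi)_\La=\{x\in R_\La\mid\xi(xN)=0\}.
\]
\end{prop}

\begin{proof}
We first show that $\pp$ contains $e_\beta$ for every real root $\beta>0$ other than $\beta_1,\dots,\beta_l$. If not, choose $\beta$ with $e_\beta\notin\pp$ as early as possible in one of the two lists $\beta_{l+1},\beta_{l+2},\dots$ and $\beta_0,\beta_{-1},\dots$. Set $n=\langle v\rho,\beta^\vee\rangle>0$ and $a=j_v(c_{s_\beta v,\rho})$. This element of $A_v$ has degree $n\beta$.

Consider the point of the line at which $\beta$ vanishes. Every other root occurring in $A_v$, including $\delta$, is positive there, except for the roots that precede $\beta$ in its list. So every monomial of degree $n\beta$ in $A_v$, other than $e_\beta^n$, involves a preceding root and lies in $\pp$.

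On the other hand, $F_\beta^nm_v$ is a nonzero extremal vector, because braid operators permute the extremal lines. Thus $a(F_\beta^n)\ne0$, and by (R2) the monomial $e_\beta^n$ occurs in $a$. Hence $a\notin\pp$, and so $s_\beta v\in S(I)$. But $\beta$ is positive at both $y_0$ and $vx_0$, which gives $|s_\beta vx_0-y_0|>|vx_0-y_0|$. This contradicts the choice of $v$.

Consequently, $A_v/\pp$ is a factor domain of $\HH^\vee_\eta$. Embed it in a field $K$, and let $\chi:A_v\to K$ be the resulting character. By \eqref{jmult}, $\xi=\chi j_v$ is a point. Proposition \ref{slice} and the $U^+$-stability of $I$ give the two descriptions of $I$. By (R2) and Lemma \ref{coherent}(1), $\xi=e^{H_p}m_v$ for some tuple $p$ of series.

The second description of $I$ shows that the $T$-weights of $Z_\La$ lie in $v\La+\sum_{s=1}^l\Z_{\ge0}\beta_s$. Together with Lemma \ref{coherent}(3), this shows that $\xi$ is $\eta$-highest. In particular $x^+_{i,1}\xi_\rho=0$, so Lemma \ref{coherent}(2) gives
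\[
\sum_sp_{i,s}C^{-s}x^+_{i,1-s}m_v=0.
\]
The summands have distinct weights. For large $s$, the root of $x^+_{i,1-s}$ is negative on $v\rho$, so $x^+_{i,1-s}m_v\ne0$. Therefore each $p_i$ is a polynomial, and $p\in\DD_\lambda(K)$ for some $\lambda$.

By Lemma \ref{coherent}(3), $\xi_\La$ has the same eigenvalues as the $\eta$-highest vector of $L_\La(p)$. That vector has weight $k_\La\lambda_\eta$, and $v\La-k_\La\lambda_\eta=t_{-\lambda_\eta}v\La$. This identifies the type.
\end{proof}

To recover $v$ from the type, we need to bound the weights in every direction.

\begin{lem}\label{polytope}
The $T$-weights of $R_\rho/I_\rho$ lie in the convex hull of $S(I)\rho$.
\end{lem}

\begin{proof}
We first show that there are finitely many. Set
\[
I^{(i)}=\{x\mid xF_i^n\in I\text{ for all }n\ge0\}.
\]
This is a $T$-invariant ideal by \eqref{leibniz}, and it is $U^+$-stable by the commutation relations of $U$. If $a$ and $b$ are minimal with $xF_i^a\notin I$ and $yF_i^b\notin I$, then $(x\circ y)F_i^{a+b}\notin I$ by \eqref{leibniz}. So $I^{(i)}$ is admissible.

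Let $U_0^-$ be the algebra generated by $F_1,\dots,F_r$. It is spanned by the monomials in the $F_i$ taken along a reduced word for the longest element of $W_0$. Iterating the construction along this word, we find that $I'=\{x\mid xU_0^-\subseteq I\}$ is admissible.

If $v'\notin S(I)$ is minimal in $W_0v'$, then $c_{v',\rho}$ lies in $I$ and is killed by $F_1,\dots,F_r$. Hence $I'\ne0$. By Proposition \ref{point}, the $T$-weights of $R_\rho/I'_\rho$ are bounded in some direction. They are also $W_0$-invariant, so they are finite in number. Since $I'\subseteq I$, the same holds for $I$.

Now take a generic linear form, and consider the $T$-weight of $R_\rho/I_\rho$ on which it is largest. Among the homogeneous $x\in R_\rho\setminus I$ with this $T$-weight, choose one whose weight $\mu$ is highest. We use the quadratic relations of $R$, which come from the $R$-matrix or, in the Poisson case, the Casimir operator (compare \cite[Section 9.1]{Jos}). They show that, unless $(\mu,\mu)=(\rho,\rho)$, the element $x\circ x$ is a linear combination of products of homogeneous elements of weights $\mu+\gamma$ and $\mu-\gamma$, with $0\ne\gamma\in Q_+$.

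By the choice of $x$, each such product has a factor in $I$. Since $x\circ x\notin I$, we have $(\mu,\mu)=(\rho,\rho)$. Thus $\mu\in W\rho$ \cite[Proposition 11.4]{Kac}, and so $\mu\in S(I)\rho$.
\end{proof}

\begin{theo}\label{normal}
Let $w=t_{-\lambda_\eta}v$, in the notation of Proposition \ref{point}. Then $\theta=wx_0-y_0$ lies in the chamber of $\eta$. In particular, $v=t_{\lambda_\theta}w$ and
\[
\ell(v)=\ell(w)+\sum_{\alpha>0}(\lambda,\alpha),
\]
where the sum runs over the positive roots of $\g$.
\end{theo}

\begin{proof}
For each $\lambda'\in W_0\lambda$, the $T$-weight $w\rho+k_\rho\lambda'$ occurs in $L_\rho(w,p)$, and hence in $R_\rho/I_\rho$. Lemma \ref{polytope} and the choice of $v$ give $|\theta+\lambda'|\le|\theta+\lambda_\eta|$. Thus $\lambda_\eta$ maximises $(\theta,-)$ on $W_0\lambda$. As $\theta$ is regular, $\lambda_\eta=\lambda_\theta$. So $\eta=\theta+\lambda_\theta$ lies in the chamber of $\theta$.

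It follows that every root is monotone along the path from $y_0$ through $wx_0$ to $vx_0$. Counting the hyperplanes crossed gives the length formula.
\end{proof}

\section{Explicit description of the invariant ideals.}

It remains to show that every type occurs. Fix $\lambda$ and $p\in\DD_\lambda(K)$. Let $\tau\in\widetilde W$ be the element of length zero with $(\tau,\lambda)\in\mathcal S$. The elements $w$ with $(w,\lambda)\in\mathcal S$ form the coset $W\tau$.

\begin{lem}\label{start}
There is a point of type $(\tau,p)$.
\end{lem}

\begin{proof}
Set $v=t_\lambda\tau$ and $\lambda_i=(\lambda,\alpha_i)$. Since $v\al=\al+\lambda$, we can use a line with dominant direction $\eta$. The roots $\beta_1,\dots,\beta_l$ are the $n\delta-\alpha$, where $\alpha$ is a positive root of $\g$ and $1\le n\le(\lambda,\alpha)$.

We claim that $\chi_p$ extends to a character $\chi$ of $A_v$ that kills all real root vectors. This is clear in the Poisson case.

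In the quantum case, we need such a character of $U_v^+$. Extend $\chi_p$ to the algebra generated by $\HH^+_\eta$ and the $x^+_{i,b}$, $b\ge0$, by sending the latter to zero. Let $M$ be the induced $U_v^+$-module, with generator $\mathbf 1$, and let $M'$ be the sum of its nonzero $T$-weight spaces. By (R3), $M'$ has codimension one. Moreover, the $T$-weight $-\alpha_i$ of $M$ is spanned by the vectors $E_{a\delta-\alpha_i}\mathbf 1$ with $a>\lambda_i$.

By \eqref{psi}, $x^+_{i,b}$ sends such a vector to a multiple of $p_{i,a+b}\mathbf 1=0$. Hence $M'$ is stable under the $x^+_{i,b}$. It is also stable under $\HH^+_\eta$ and the forward root vectors of $U_v^+$. So $M'$ is a submodule, and $M/M'$ provides the character.

Thus $\xi=\chi j_v=e^{H_p}m_v$ is a point. For $b\ge0$ and $s\le\lambda_i$, the root $\alpha_i+(b-s)\delta$ is positive on $v\al$, so $x^+_{i,b-s}m_v=0$. By Lemma \ref{coherent}(2), $x^+_{i,b}\xi=0$. Now Lemma \ref{coherent}(3) and (R1) show that $\xi$ is $\eta$-highest of type $(\tau,p)$.
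\end{proof}

\begin{lem}\label{reflect}
Let $\xi$ be an $\eta$-highest point of type $(w,p)$, and let $0\le i\le r$ satisfy $(\alpha_i,\eta)>0$. Then there is a point of type $(s_iw,p)$.
\end{lem}

\begin{proof}
We have $E_i\xi_\La=0$. Let $n_\La$ be the value of $\alpha_i^\vee$ on the $T$-weight of $\xi_\La$. It is additive in $\La$. Each homogeneous component of $\xi_\La$ is a highest vector of weight $n_\La$ for the $i$th rank one subalgebra. Hence $F_i^{n_\La+1}\xi_\La=0$, and $\xi'_\La=F_i^{n_\La}\xi_\La$ is a nonzero multiple of $T_i\xi_\La$.

When we expand $\xi\bigl((x\circ y)F_i^{n_\La+n_{\La'}}\bigr)$ by \eqref{leibniz}, exactly one term survives. So $\xi'$ is a point.

The space $Z'=\sum_nF_i^nZ_\La$ is stable under $U^+$ and $F_i$. It is integrable for the rank one subalgebra, since it is generated by an integrable vector. As $(\alpha_i,\eta)>0$, its top $T$-weight space in the direction $\eta$ is $K\xi_\La$. Applying $T_i$, we see that its top $T$-weight space in the direction $s_i\eta$ is $K\xi'_\La$. Thus $\xi'$ is $s_i\eta$-highest.

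Let $\zeta$ be the $\eta$-highest vector of $L_\La(p)$. The vectors $\xi_\La$ and $\zeta$ afford the same character of $\HH^+_\eta$. So $T_i\xi_\La$ and $T_i\zeta$ afford the same character of $T_i\HH^+_\eta=\HH^+_{s_i\eta}$. Their $T$-weights differ by $s_iw\La$, so $\xi'$ has type $(s_iw,p)$.
\end{proof}

\begin{theo}\label{invariant}
In both the quantum and the Poisson case, $\mathcal X^T\setminus\{0\}$ is in bijection with
\[
\bigsqcup_{(w,\lambda)\in\mathcal S}\operatorname{Spec}\mathcal O(\DD_\lambda).
\]
The admissible ideal labelled by $(w,\lambda,\qq)$ is $I(e^{H_p}m_v)$. Here $p$ is any tuple with $\qq(p)=\qq$, and $v=t_{\lambda_\theta}w$ with $\theta=wx_0-y_0$. The element $H_p$ is taken in the chamber of $\theta$.
\end{theo}

\begin{proof}
By Lemma \ref{admissible} and Propositions \ref{point} and \ref{unique}, each nonzero member of $\mathcal X^T$ has a label, and the label does not depend on $y_0$. By Theorem \ref{normal}, the ideal is given by the stated formula. The value of $e^{H_p}m_v$ on any element of $R$ is a polynomial over $\C$ in the coefficients of $p$, so $I(e^{H_p}m_v)$ depends on $p$ only through $\qq(p)$. Hence the label determines the ideal.

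We prove by induction on $\ell(w)$ that every label occurs. For $w=\tau$, apply Lemmas \ref{start} and \ref{pointideal}.

Suppose that $I$ has label $(w,\lambda,\qq)$ and that $\ell(s_iw)>\ell(w)$, so that $\alpha_i(wx_0)>0$. Choose $y_0$ so close to the $i$th wall of $\al$ that $\alpha_i(y_0)<\alpha_i(wx_0)$. By Theorem \ref{normal}, the point attached to $I$ and $y_0$ is $\eta$-highest with $(\alpha_i,\eta)>0$. Lemmas \ref{reflect} and \ref{pointideal} now give an ideal with label $(s_iw,\lambda,\qq)$.
\end{proof}

The ideal of $A$ with $\lambda=0$ and $w=v$ corresponds to $I(m_v)$, the annihilator of the Demazure modules $U^+m_v$. We denote it by $P_v$.

\section{Completely prime ideals and Poisson prime ideals.}

\subsection{Rings of fractions.}

For a graded Ore domain $B$, let $\Fr B$ denote its localisation at the nonzero elements that are $T$-homogeneous (and of a single degree $\La$, if $B$ is also graded by $P_+$).

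Let $v=s_{i_1}\cdots s_{i_l}$ be reduced. Let $\mathcal T_v$ be the quantum torus, or the Poisson torus, on generators $t_a$ of degree $\alpha_{i_a}$, defined by the skew form
\[
\omega_{ab}=(\alpha_{i_a},\alpha_{i_b})\qquad(a<b),
\]
with the overall sign appropriate to the product of $A$. Feigin's homomorphism $A\to\mathcal T_v$ has kernel $P_v$ and induces an isomorphism
\begin{equation}\label{feigin}
\Fr(A/P_v)\cong\Fr\mathcal T_v.
\end{equation}
In the quantum case this is proved in \cite{Ber}. In the Poisson case it is the birational parametrisation of a unipotent cell by a product of root subgroups.

\begin{prop}\label{birational}
Let $P\in\mathcal X^T$ have label $(w,\lambda,\qq)$, let $v$ be as in Theorem \ref{invariant}, and let $F$ be the residue field of $\qq$. Then $\Fr(A/P)\cong\Fr(F\otimes\mathcal T_v)$, compatibly with $T$-weights and, in the Poisson case, with brackets.
\end{prop}

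\begin{proof}
Set $Y=\{y\in R\mid y(U_v^-)_+=0\}$. By (R3), this is a subalgebra, and it contains the $c_v$. It does not depend on $p$.

We first show that each $x\in R_\La$ satisfies $c_v\circ x\in R^N\circ Y$ for a suitable $c_v$. The multiplication map $R^N_{\La'}\otimes Y_{\La'}\to R_{2\La'}$ is injective. To see this, suppose that $\sum x_s\circ y_s=0$, where the $x_s$ are homogeneous and independent, and $y_s\ne0$ has weight $v(\La'-\gamma_s)$. Let $\gamma_1$ have maximal height. By (R4), there is a homogeneous $u\in N$ with $y_1u=c_v$. Every $y_su$ is then a multiple of $c_v$, and \eqref{Nlinear} gives a linear relation among the $x_s$, which is impossible.

By (R4), the source and target have equal dimensions in a given weight $2v\La'+\nu$ once $\La'$ is sufficiently dominant. This proves the assertion.

Let $\xi=e^{H_p}m_v$ be the point of Proposition \ref{point}. It takes values in $F$. Set $E=R/I(\xi)$, and let $\overline E$ be the quotient of $F\otimes R$ defined by the same condition $\xi(xU^+)=0$. The proof of Lemma \ref{pointideal} shows that $\overline E$ is a domain containing $E$.

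The algebra $F\otimes Y$ embeds in $\overline E$. Indeed, given $0\ne y\in F\otimes Y_\La$, take a component of weight $v\La+\nu$ with $\nu$ of minimal height. Choose $u\in N_\nu$ with $y(um_v)\ne0$. Then $\xi(yu)=y(um_v)\ne0$.

Next, $x=\xi(x)c_v$ in $\overline E$ for every $T$-homogeneous $x\in R^N_\La$. If $x$ has $T$-weight $v\La$, this holds because $\xi_\La$ spans that weight space of $Z_\La$. Otherwise, $x\in I(\xi)$ by Proposition \ref{point}.

It follows that left multiplication by a suitable $c_v$ moves any element of $\overline E$ into $F\otimes Y$. Also, $F$ is the field of fractions of the ring of values $\xi(x)=xc_v^{-1}$, $x\in R^N$. The algebra $F\otimes Y$ is an Ore domain, because the case $p=1$ embeds it in a polynomial ring over $F\otimes\mathcal T_v$. Therefore
\[
\Fr E=\Fr(F\otimes Y).
\]
The part of $\Fr E$ of degree $\La=0$ is $\Fr(A/P)$. The same argument for $p=1$ identifies the degree zero part of $\Fr(F\otimes Y)$ with $\Fr(F\otimes A/P_v)$. Now apply \eqref{feigin}.

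In the Poisson case, $R$ carries the semiclassical bracket. By (R4), each weight space of $Y$ in sufficiently dominant degree is the specialisation of the quantum one. Hence $Y[c_v^{-1}]$ is closed under the bracket. The elements of $F$ have degree and $T$-weight zero and are killed by the $E_i$, so they are Poisson central by \eqref{inner}. Thus the identifications above preserve brackets.
\end{proof}

\subsection{The main theorem.}

Let $\Gamma_v\subseteq\Z^l$ be the radical of $\omega$.

\begin{lem}\label{radical}
The rank of $\Gamma_v$ is $m(v)$, and distinct monomials with exponents in $\Gamma_v$ have distinct $T$-weights.
\end{lem}

\begin{proof}
For $n\in\mathbb Q^l$, set $\mu_a=\sum_{b>a}n_b\alpha_{i_b}-\sum_{b\le a}n_b\alpha_{i_b}$. Then $n$ lies in the radical if and only if $(\alpha_{i_a},\mu_{a-1}+\mu_a)=0$ for all $a$, that is, $\mu_a=s_{i_a}\mu_{a-1}$. Since $\mu_l=-\mu_0$, the degree map $n\mapsto\mu_0$ identifies $\mathbb Q\Gamma_v$ with the kernel of $1+v$ on $\mathbb Q\otimes Q$. As $v\delta=\delta$, this kernel maps isomorphically onto the kernel of $1+v$ modulo $\delta$.
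\end{proof}

\begin{theo}\label{main}
Let $\gh$ be an untwisted affine Lie algebra and let $q$ be transcendental. The nonzero completely prime ideals of $U_q^+(\gh)$ and the nonzero Poisson prime ideals of $\mathcal O(\mathcal N)$ are both parametrised by
\[
\bigsqcup_{(w,\lambda)\in\mathcal S}\operatorname{Spec}\mathcal O\bigl(\DD_\lambda\times(\C^\times)^{m(w)}\bigr).
\]
In both cases, passing to the largest $T$-invariant subideal corresponds to the projection onto $\DD_\lambda$. The $T$-invariant Poisson prime with label $(w,\lambda,\qq)$ defines a subvariety of dimension
\[
\ell(w)+\sum_{\alpha>0}(\lambda,\alpha)+\dim\mathcal O(\DD_\lambda)/\qq.
\]
\end{theo}

Here the dimension is the transcendence degree of the function field.

\begin{proof}
Let $J\in\mathcal X$, and let $P$ be its largest $T$-invariant subideal. A graded ring without homogeneous zero divisors is a domain when the grading group is free abelian, so $P\in\mathcal X^T$.

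Suppose first that $P\ne0$, and use the notation of Proposition \ref{birational}. The possible $J$ correspond to the completely prime (respectively, Poisson prime) ideals of the noetherian ring $\Fr(F\otimes\mathcal T_v)$.

The ideals of the quantum torus $F\otimes\mathcal T_v$ are generated by their intersections with its centre $F[\Gamma_v]$, and its primes correspond to those of the centre \cite{GL}. The same holds for Poisson ideals of a Poisson torus. All these primes are completely prime, because $\Z^l/\Gamma_v$ is free. By Lemma \ref{radical}, the nonzero $T$-homogeneous elements of the centre are units, so none of these primes contains a nonzero $T$-homogeneous element.

The possible $J$ are therefore parametrised by $\operatorname{Spec}F[\Gamma_v]$. Since $m(v)=m(w)$, a basis of $\Gamma_v$ identifies this set with the fibre over $\qq$ in the statement. The dimension formula follows from Proposition \ref{birational} and Theorem \ref{normal}.

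It remains to show that $P=0$ forces $J=0$. If not, take a nonzero $f=f_1+\dots+f_n\in J$ with as few $T$-homogeneous components as possible. Then $n\ge2$. For homogeneous $a\in A$, the element $f_1af-faf_1$ lies in $J$ and has fewer components, so it is zero. Hence $f_1af_2=f_2af_1$. In the Poisson case we obtain $f_1\{a,f_2\}=f_2\{a,f_1\}$ in the same way.

These identities also hold for the homogeneous components $g_1,g_2$ of largest degree in $f_1,f_2$. As in the proof of Lemma \ref{finite}, $g_1,g_2\notin P_v$ for a sufficiently long translation $v$. By \eqref{feigin}, $g_2^{-1}g_1$ is then a central (respectively, Poisson central) fraction of $\mathcal T_v$ with nonzero $T$-weight. This is impossible, since $\Gamma_v=0$ by Lemma \ref{radical}.
\end{proof}

\begin{examples}
{\bf(a)} Loop rotation acts on labels by $p(z)\mapsto p(az)$. So a member of $\mathcal X^T$ is invariant under the full torus $\operatorname{Hom}(Q,\C^\times)$ exactly when $\qq$ is invariant under these substitutions. There are uncountably many such ideals, whereas the Schubert ideals $P_v$ are countable.

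{\bf(b)} Let $\g=\mathfrak{sl}_n$ with $n\ge3$. Give $\C[t_i\mid i\in\Z/n]$ the bracket $\{t_i,t_{i+1}\}=\pm t_it_{i+1}$, with one fixed sign and with nonadjacent variables commuting. Sending $e_i$ to $t_i$ and fixing a nonzero value of $t_0\cdots t_{n-1}$ defines a $T$-invariant Poisson subvariety of dimension $n-1$.

It is not stable under loop rotation, so $\lambda\ne0$. The dimension formula forces $\ell(w)=0$ and $\lambda\in\{\varpi_1^\vee,\varpi_{n-1}^\vee\}$. These subvarieties consist of periodic bidiagonal matrices and their inverses, whose nonnegative members are the whirls and curls of \cite{LP}. Thus the additional generators required by total positivity in loop groups appear here as the smallest invariant Poisson subvarieties that are not Schubert varieties.
\end{examples}

\end{document}
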